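\documentclass[leqno]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{examples}[theorem]{Examples}

\let\ge\geqslant
\let\le\leqslant
\let\eps\varepsilon
\newcommand\g{{\mathfrak g}}
\newcommand\CC{{\mathbb C}}
\newcommand\W{{\mathcal W}}
\newcommand\OO{{\mathcal O}}
\newcommand\tf{{\tilde f}}
\newcommand\te{{\tilde e}}
\newcommand\gen[1]{\langle#1\rangle}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\rk{rk}

\title{Minimal models of classical affine W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

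This paper classifies the classical affine W-algebras $\W(\g,f)$ of simple Lie algebras up to free fields, allowing localization and finite extension. It also determines how many free fields can be split off from each of them, and what is left.

The study of the integrable systems attached to $\W(\g,f)$ is helped by expressing as much of this algebra as possible through free fields. With this aim Elashvili, Jibladze and Kac \cite{EJK} looked for the largest abelian subspaces in the term $\g_1$ of a Dynkin grading, which refine the generalized Miura map of \cite{DSKV}. We pose the corresponding extremal problem for the W-algebra itself, and allow all algebraic changes of variables.

Let $K(\g,f)$ be the algebraic closure of the field of fractions of $\W(\g,f)$. It is a Poisson vertex algebra. For such a field $K$, let $K^{[m]}$ be obtained by adjoining $m$ independent $\beta\gamma$-systems and closing algebraically again. We show that among the distinguished orbits whose closure contains $f$ there is a smallest one, $d(f)$. With $N(f)=\frac12(\dim\g^f-\dim\g^{d(f)})$, our results are the following.

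\begin{itemize}
\item \emph{Classification} (Theorem \ref{classification}). One has $K(\g,f)\cong K(\g,d(f))^{[N(f)]}$, and the pair $(\g,d(f))$ is a complete invariant of $K(\g,f)$ up to adjoining $\beta\gamma$-systems.
\item \emph{Uniqueness of the minimal model} (Theorem \ref{minimal}). Let $L$ be any Poisson field in the sense of Section \ref{recoll}, not assumed to come from a W-algebra. If $L^{[m]}\cong K(\g,f)^{[n]}$ for some $m,n$, then $L$ contains $K(\g,d(f))$. In particular, the largest number of $\beta\gamma$-systems that can be split off from $K(\g,f)$ is exactly $N(f)$, and the remaining factor is then always $K(\g,d(f))$.
\end{itemize}
The proofs do not use the classification of nilpotent orbits.

The closest earlier results concern inverse Hamiltonian reduction, which embeds a W-algebra in the W-algebra of a larger orbit tensored with free fields. It goes back to Semikhatov \cite{Se} and Adamovi\'c \cite{Ad}, was extended in \cite{Fe,FKN} among others, and was established in type A at generic level by Butson and Nair \cite{BN}. Those works treat quantum W-algebras, whereas we treat only classical ones, at nonzero level. In this setting Corollary \ref{inverse} decides, for every $\g$ and every pair of orbits, whether such an embedding exists. Our question is also a differential analogue of the Gelfand--Kirillov problem, for which see \cite{FMO,Pr}.

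Several tools have earlier sources. Moving $h$ along a torus that centralizes $f$ is done in \cite{EK,GGS}. The use of inverse Poisson operators follows the point of view of \cite{Wi}. Lemma \ref{slice} and its use in Lemma \ref{complete} adapt the reduction of connections in \cite{BV}. Arguing by the highest derivative is in the spirit of Hilbert \cite{Hi}.

\section{Recollections}\label{recoll}

Let $\g$ be a simple Lie algebra over $\CC$, with adjoint group $G$ and invariant form $(\cdot|\cdot)$ for which long roots have square length $2$. For a nilpotent $f$ we fix an $\mathfrak{sl}_2$-triple $(e,h,f)$, zero if $f=0$. It gives the Dynkin grading $\g=\bigoplus\g_j$ by eigenvalues of $\ad h$ and the Slodowy slice $S_f=f+\g^e$. We write $f\le\tf$ if $f\in\overline{G\tf}$, and $f<\tf$ if moreover the orbits differ.

The following facts are standard \cite{CM,Sl}. One has $\g=\g^e\oplus[f,\g]=\g^f\oplus[e,\g]$ and $[e,\g]=(\g^e)^\perp$. The slice meets a nilpotent orbit $G\tf$ iff $f\le\tf$, and it meets $Gf$ only in $f$. For all $a\in S_f$ one has $\g^e+[a,\g]=\g$. A nilpotent is \emph{distinguished} if it lies in no proper Levi subalgebra, or equivalently if no nontrivial torus centralizes its triple. Distinguished nilpotents are even.

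For Poisson vertex algebras see \cite{BDSK}. We write $F\gen y$ for the field generated over a differential field $F$ by finitely many differential indeterminates $y$, and $a'=\partial a$.

\begin{definition}
A \emph{Poisson field of rank $n$} is the field $K=\overline{\CC\gen{u_1,\dots,u_n}}$ with a structure of Poisson vertex algebra. Its \emph{Poisson matrix} in the coordinates $u$ is the matrix $H$ over $K[\partial]$ with $H_{ij}(\lambda)=\{{u_j}_\lambda u_i\}$. The Poisson field $K^{[m]}$ is $\overline{K\gen{\gamma_1,\beta_1,\dots,\gamma_m,\beta_m}}$, where the new variables commute with $K$ and the only nonzero brackets among them are $\{{\gamma_i}_\lambda\beta_i\}=-\{{\beta_i}_\lambda\gamma_i\}=1$.
\end{definition}

Brackets extend uniquely to fields of fractions and to algebraic extensions. For a tuple $v$ in $K$ let $D_v=\bigl(\sum_k\frac{\partial v_i}{\partial u_j^{(k)}}\partial^k\bigr)$ be its Fr\'echet derivative. The matrix of brackets of the $v_i$ is $D_vHD_v^*$.

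Ranks and inverses of matrices are taken over the skew field $K(\partial)$. For a square matrix $T$ over $K[\partial]$, let $M(T)$ be the quotient of the left module of rows by the rows of $T$, and put $\deg T=\dim_KM(T)$. This is the degree of the Dieudonn\'e determinant \cite{CDSK}. It is finite iff $T$ has full rank, and zero iff $T$ is invertible over $K[\partial]$. It is additive in products, and $\deg T^*=\deg T$.

A \emph{connection} over a differential field $F$ is an element $A\in\g\otimes F$. We put $\nabla_A=\partial+\ad A$. The gauge transform of $A$ by $g\in G(F)$ is $A^g=\Ad(g^{-1})A+g^{-1}g'$. An \emph{$f$-oper} is a connection $f+q$ with $q\in\g^e\otimes F$.

For an $f$-oper, write $\nabla_{f+q}$ as a block matrix from $\g^f\oplus[e,\g]$ to $\g^e\oplus[f,\g]$. The block $[e,\g]\to[f,\g]$ is invertible over $F[\partial]$, since $\ad f$ is a bijection of degree $-2$ between these spaces and $\partial+\ad q$ does not lower the degree. Let $H_f(q):\g^f\to\g^e$ be the Schur complement of this block. We use the description of $\W(\g,f)$ as a Dirac reduction \cite{BFOFW,Di}: \emph{it is the algebra of differential polynomials in the coordinates of $q\in\g^e$, with Poisson matrix $H_f(q)$.} The corresponding Poisson field is $K(\g,f)$, and the connection $f+q$ over it is the \emph{generic $f$-oper}.

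For a connection $A$ over a Poisson field $K$ put $\Omega(A)=D_A^*\nabla_A^{-1}D_A$. The properties of Schur complements and the self-duality of $\g$ give, for every $f$-oper over $K$,
\begin{equation}\label{schur}
M(H_f(q))\cong(\g\otimes K,\nabla_{f+q}),\qquad \Omega(f+q)=D_q^*H_f(q)^{-1}D_q.
\end{equation}
In particular $\deg H_f(q)=\dim\g$.

A \emph{$1$-form} is a sum $\theta=\sum a\,\delta b$ with $a,b\in K$, viewed as the map $X\mapsto\sum aD_bX$ from $K^n$ to $K/\partial K$. Thus $\delta$ obeys the chain rule and $a\,\delta(b')=-a'\delta b$. Its variational differential is the matrix $d\theta=\sum(D_b^*D_a-D_a^*D_b)$. We write $\theta_1\equiv\theta_2$ if $d\theta_1=d\theta_2$; for example $a\,\delta b\equiv-b\,\delta a$. If $A$ is the generic $f$-oper, the Poisson matrix of $K(\g,f)^{[m]}$ satisfies
\begin{equation}\label{inverseH}
H^{-1}=\Omega(A)+d\Bigl(\sum_{i=1}^m\beta_i\,\delta\gamma_i\Bigr).
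\end{equation}
By the chain rule this holds in any coordinates.

\begin{lemma}\label{recognition}
Let $K$ be a Poisson field of rank $\dim\g^f+2m$ with $\deg H=\dim\g$. Suppose that \eqref{inverseH} holds for some $f$-oper $A=f+q$ and some $\beta_i,\gamma_i\in K$. Then $(q,\gamma,\beta)$ defines an isomorphism $K(\g,f)^{[m]}\cong K$.
\end{lemma}
\begin{proof}
Put $v=(q,\gamma,\beta)$, and let $H_0$ be the Poisson matrix of $K(\g,f)^{[m]}$ evaluated at $v$. By \eqref{schur}, $H^{-1}=D_v^*H_0^{-1}D_v$. So the square matrix $D_v$ has full rank and $D_vHD_v^*=H_0$. Hence the $v_i$ are differentially independent and have the required brackets. Comparing degrees gives $\deg D_v=0$. Therefore the differentials of the $v_i^{(k)}$ span the K\"ahler differentials of $K$, and $K$ is algebraic over $\CC\gen v$.
\end{proof}

\begin{lemma}\label{gauge}
Let $g\in G(K)$ and $\mu=g^{-1}D_g$. Then $\Omega(A)=\Omega(A^g)+\Omega_g$, where
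\begin{equation}\label{omegag}
\Omega_g=\mu^*D_{A^g}-D_{A^g}^*\mu-\mu^*\nabla_{A^g}\mu .
\end{equation}
If $g$ is a $K$-point of a unipotent subgroup of $G$, then $\Omega_g=d(A|\delta g\,g^{-1})$.
\end{lemma}
\begin{proof}
We have $\Ad(g^{-1})D_A=D_{A^g}-\nabla_{A^g}\mu$ and $\nabla_{A^g}=\Ad(g^{-1})\nabla_A\Ad(g)=-\nabla_{A^g}^*$. Substitution gives \eqref{omegag}. By the Maurer--Cartan equation, $\Omega_g=d(A^g|g^{-1}\delta g)-\mu^*\partial\mu$. In the unipotent case $\mu^*\partial\mu$ and $(g^{-1}g'|g^{-1}\delta g)$ vanish, because the form is zero on the Lie algebra of a unipotent subgroup.
\end{proof}

\begin{lemma}\label{constant}
\emph{(a)} Let $F$ be an algebraically closed differential field. If a tuple $b$ in $\overline{F\gen{w_1,\dots,w_r}}$ satisfies $b'=P(b)$, where $P$ is polynomial with coefficients in $F(w_1,\dots,w_r)$, then $b$ has entries in $F$.

\emph{(b)} Let $A$ be the generic $f$-oper, $E=\overline{K(\g,f)\gen y}$, and $V$ a finite-dimensional $\g$-module. Every vector of $V\otimes E$ killed by $\partial+A$ lies in $V^\g$. Every $(\partial+A)$-stable subspace is $V_0\otimes E$ for a submodule $V_0$.
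\end{lemma}
\begin{proof}
(a) Otherwise let $k$ be the largest integer such that $\partial b/\partial w_i^{(k)}\ne0$ for some $i$. Applying $\partial/\partial w_i^{(k+1)}$ to the equation gives $\partial b/\partial w_i^{(k)}=0$, a contradiction.

(b) A subspace is the graph of a matrix, and stability is a Riccati equation for this matrix. By (a) with $F=\CC$, the vector or subspace is defined over $\CC$. It is then killed, respectively preserved, by $f$ and by $\g^e$. These generate $\g$.
\end{proof}

\section{Reduction to distinguished nilpotents}

\begin{proposition}\label{reduction}
If $f$ is not distinguished, there are a nilpotent $\tf>f$ and an isomorphism $K(\g,f)\cong K(\g,\tf)^{[N]}$, with $2N=\dim\g^f-\dim\g^{\tf}$, under which the two generic opers are gauge equivalent.
\end{proposition}

\begin{proof}
\emph{Step 1: the grading.} Choose a semisimple $s\ne0$ centralizing $(e,h,f)$ such that $\ad s$ has integer eigenvalues. It has a negative eigenvalue on $\g^e$, since $\g^e$ generates $\g$ under $\ad f$. So there is a rational $t>0$ for which the least eigenvalue of $\ad(h/2+ts)$ on $\g^e$ is $-1$. Let $\g=\bigoplus_{j\in\mathbb Q}\g(j)$ be the eigenspace decomposition for this operator, and let $G(0)$ be the connected subgroup with Lie algebra $\g(0)$. Then $f\in\g(-1)$.

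The group $G(0)$ has an open orbit in $\g(-1)$ \cite{Vi}. Take $\tf$ in this orbit, with a triple such that $\te\in\g(1)$ and $\tilde h\in\g(0)$. Clearly $f\le\tf$. Put
\[
n(\Delta)=\rk(\ad\tf|_{\g(\Delta)})-\rk(\ad f|_{\g(\Delta)})=\dim\g^e(\Delta-1)-\dim\g^{\te}(\Delta-1)\ge0 .
\]
Transposition gives $n(\Delta)=n(1-\Delta)$. Also $n(\Delta)=0$ for $\Delta<0$, and $n(0)=\dim\g^e(-1)>0$. Hence $\tf>f$ and
\begin{equation}\label{count}
N=\sum_{0\le\Delta<1/2}n(\Delta)+\tfrac12n(\tfrac12).
\end{equation}

Give the coordinates on $\g^e(\Delta-1)$ weight $\Delta$, and let $\partial$ raise weights by $1$. Let $z_1,\dots,z_{n(0)}$ be the coordinates of weight $0$ and put $k=\overline{\CC(z)}$. Let $R\subset K(\g,f)$ be the polynomial ring over $k$ in the other coordinates and all derivatives of coordinates. It is a graded differential ring with $R_0=k$. Call a connection \emph{homogeneous} if it lies in $\bigoplus_j\g(j-1)\otimes R_j$. The generic $f$-oper $A$ is homogeneous. Homogeneity is preserved by $G(0)(k)$, and by $\exp\xi$ for $\xi=\sum_{j>0}\xi_j$ with $\xi_j\in\g(j)\otimes R_j$.

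\emph{Step 2: passing to an $\tf$-oper.} The component $A_0$ of $A$ in $\g(-1)$ is the generic point of $f+\g^e(-1)$. Over $k$ we have
\begin{equation}\label{transversal}
\g^e(\Delta-1)+[A_0,\g(\Delta)]=\g(\Delta-1),
\end{equation}
because this open condition holds at $f$. The case $\Delta=0$ shows that $G(0)\times(f+\g^e(-1))\to\g(-1)$ is dominant. So $\Ad(l^{-1})A_0=\tf$ for some $l\in G(0)(k)$.

The component of $(A^l)^{\exp\xi}$ in $\g(j-1)$ is that of $A^l$, plus $[\tf,\xi_j]$, plus terms involving the $\xi_i$ with $i<j$. Choosing the $\xi_j$ in increasing order, we obtain a homogeneous $\tf$-oper $B=\tf+q$.

Write $l=g_1\cdots g_r$ with the $g_i$ in root subgroups of $G(k)$, and apply Lemma \ref{gauge} to each factor. The resulting $1$-forms add up to
\[
(A|\delta l\,l^{-1})+\sum_i\bigl((g_1\cdots g_{i-1})^{-1}(g_1\cdots g_{i-1})'\,\big|\,\delta g_i\,g_i^{-1}\bigr).
\]
This has weight $1$: it is a sum of terms $a\,\delta b$ with $a\in R_{1-\Delta}$, $b\in R_\Delta$. The $1$-form of $\exp\xi$ also has weight $1$. Therefore $H^{-1}=\Omega(B)+d\theta$ with $\theta$ of weight $1$.

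\emph{Step 3: normal form of $\theta$.} Let $R^-$ be the $k$-algebra generated by the coordinates with weights in $(0,\frac12]$. For $0<\Delta\le\frac12$ let $A_\Delta$ and $q_\Delta$ be the components of weight $\Delta$. Modulo products of elements of positive weight, $q_\Delta$ is the projection of $\Ad(l^{-1})A_\Delta$ to $\g^{\te}$ along $[\tf,\g]$. By \eqref{transversal} the coordinates of $q_\Delta$ are linearly independent over $k$ modulo such products. Hence $R^-$ is freely generated over $k$ by these coordinates together with $n(\Delta)$ further elements $y$ of each weight $\Delta\in(0,\frac12]$.

Expand $\theta$ in the variations of the original coordinates. If a coordinate $u$ has weight greater than $\frac12$, replace $a\,\delta u$ by $-u\,\delta a$; here $a\in R^-$. So, up to $\equiv$, the form $\theta$ involves only the $\delta z$, the $\delta y$ and the $\delta q_\Delta$ with $\Delta\le\frac12$.

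Let $y_a$ be the elements $y$ of weight $\frac12$. The coefficient of $\delta y_b$ is $\sum_ac_{ab}y_a+p_b$, where $c_{ab}\in k$ and $p_b\in R^-$ does not involve the $y_a$. Replace $p_b\,\delta y_b$ by $-y_b\,\delta p_b$. Up to $\equiv$ and terms in the $\delta z$, the symmetric part of $(c_{ab})$ contributes nothing, and its skew part contributes at most $\frac12n(\frac12)$ terms $\beta\,\delta\gamma$. By \eqref{count} we obtain
\[
\theta\equiv(\zeta|\delta q)+\sum_{i=1}^N\beta_i\,\delta\gamma_i,\qquad \zeta\in\bigoplus_{j\ge1/2}\g^{\tf}(j)\otimes R_j .
\]

\emph{Step 4: removing $\zeta$.} Since $[\tf,\zeta]=0$, the recursion of Step 2 gives $\eta\in\bigoplus_{j>1/2}([\te,\g]\cap\g(j))\otimes R_j$ such that $B^g$ is an $\tf$-oper for $g=\exp\psi$, $\psi=\zeta+\eta$. We have $\delta g\,g^{-1}=\delta\psi+\frac12[\psi,\delta\psi]+\cdots$. The omitted terms have degree at least $\frac32$, so they are orthogonal to $B$. The second term pairs with $B$ to give $\frac12(\tf|[\zeta_{1/2},\delta\zeta_{1/2}])=0$. As $\eta\perp\g^{\te}$,
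\[
(B|\delta g\,g^{-1})=(B|\delta\psi)\equiv-(\psi|\delta q)=-(\zeta|\delta q).
\]
Thus $H^{-1}=\Omega(B^g)+d(\sum\beta_i\,\delta\gamma_i)$, and Lemma \ref{recognition} applies.
\end{proof}

\section{Separating distinguished nilpotents}

We first show that the Poisson field remembers the generic oper up to gauge.

\begin{proposition}\label{remember}
Suppose that $K(\g_1,f_1)^{[m]}\cong K(\g_2,f_2)^{[n]}=K$. Then $\g_1$ can be identified with $\g_2$ so that the two generic opers are gauge equivalent over $K$.
\end{proposition}
\begin{proof}
The two Poisson matrices are related by $H_2=DH_1D^*$ with $D$ invertible over $K[\partial]$. The $\beta\gamma$-blocks do not contribute to $M(H_i)$. So \eqref{schur} gives an isomorphism $T:\g_1\otimes K\to\g_2\otimes K$ of differential modules.

The pullback of the bracket of $\g_2$ is a horizontal vector in $\operatorname{Hom}(\Lambda^2\g_1,\g_1)\otimes K$. By Lemma \ref{constant}(b) it is constant and $\g_1$-invariant. The adjoint module occurs once in its exterior square \cite{Ko}, so this vector is a nonzero multiple of the bracket of $\g_1$. After rescaling by a constant, $T$ is an isomorphism of Lie algebras. It is therefore an isomorphism defined over $\CC$ followed by $\Ad(g^{-1})$ for some $g\in G(K)$, and $g$ is the required gauge transformation.
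\end{proof}

It remains to decide when the generic $f$-oper is gauge equivalent to an $\tf$-oper. We use a projective version of this condition.

\begin{definition}
Let $\tilde\g_j$ be the Dynkin grading of $\tf$, and let $\tilde P$ be the parabolic subgroup with Lie algebra $\tilde\g_{\ge0}$. An \emph{$\tf$-flag} of a connection $A$ over $F$ is a point $g\tilde P\in(G/\tilde P)(F)$ with $A^g\in\tilde\g_{\ge-2}\otimes F$.
\end{definition}

A connection gauge equivalent to an $\tf$-oper has an $\tf$-flag.

All valuations $v$ below are discrete and trivial on $\CC$. We denote the valuation ring by $\OO$, a uniformizer by $\pi$, and the residue of $a\in\OO$ by $\bar a$. Call a derivation $D$ \emph{bounded} if $v(Da)\ge v(a)$ for all $a$; it then acts on the residue field. Call $v$ \emph{admissible} if $\partial$ is bounded.

Boundedness passes to the completion and to finite extensions. Indeed, a finite extension of a complete field is composed of an unramified one and one of the form $\varpi^n=\pi$. In the first, the ring is generated by a root $b$ of a polynomial whose derivative at $b$ is a unit, so $Db$ is integral. In the second, $D\varpi/\varpi=D\pi/(n\pi)$ is integral.

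\begin{lemma}\label{special}
Let $v$ be admissible and $A\in\g\otimes\OO$. The reduction of an $\tf$-flag of $A$, defined over any finite extension, is an $\tf$-flag of $\bar A$.
\end{lemma}
\begin{proof}
Pass to that extension. Since $G/\tilde P$ is projective and $G\to G/\tilde P$ is locally trivial, the flag has a representative $g\in G(\OO)$. Now reduce $A^g$.
\end{proof}

\begin{lemma}\label{slice}
Let $F$ be complete for an admissible valuation, let $\eps\ne0$ with $v(\eps)>0$, and let $B\in\g\otimes\OO$ with $\bar B\in S_f$. Then $\eps^{-2}B$ is gauge equivalent over $F$ to an $f$-oper.
\end{lemma}
\begin{proof}
For $n\ge1$ and $\xi\in\g\otimes\OO$, the gauge transformation $\exp(\pi^n\xi)$ adds $\pi^n[B,\xi]$ to $B$ modulo $\pi^{n+1}$. Since $\g^e+[\bar B,\g]=\g$, a convergent product of such transformations moves $B$ into $S_f$. Then $\eps^h$ moves $\eps^{-2}B$ into $f+\g_{\ge0}\otimes F$. The recursion in Step 2 of Proposition \ref{reduction}, applied to the Dynkin grading, finishes the proof.
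\end{proof}

We shall descend on the order by means of \emph{degree valuations}. Let $E=F\gen{w_1,\dots,w_r}$, and for $\nu\in\mathbb Z_{\ge0}^r$ put $E_\nu=F(w_i^{(j)}:j<\nu_i)$. Let $v_i$ be minus the total degree in $w_i$ and its derivatives. This valuation is admissible. Its residue field is again of the form $F\gen{w_1,\dots,w_r}$, the new $i$-th indeterminate being the residue of $w_i'/w_i$. If $\nu_i>0$, the residue field of $E_\nu$ is generated by the other variables and the ratios $w_i^{(j)}/w_i$ with $j<\nu_i$. Thus
\begin{equation}\label{descent}
\text{reduction at $v_i$ takes $E_\nu$ to the field of the same kind with $\nu_i$ lowered by $1$.}
\end{equation}

The descent will end in the following situation.

\begin{lemma}\label{finite}
Let $(e_*,h_*,f_*)$ be the triple of a distinguished nilpotent. If $e_*,h_*\in\tilde\g_{\ge0}$ and $f_*\in\tilde\g_{\ge-2}$, then $\tf\le f_*$.
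\end{lemma}
\begin{proof}
The space $V=\g^{f_*}\cap\tilde\g_{>0}$ is $h_*$-stable. The $\mathfrak{sl}_2$-module it generates is $\sum_j(\ad e_*)^jV$, which lies in $\tilde\g_{>0}$. If $V\ne0$, the triple therefore normalizes a nontrivial unipotent subgroup. By the Borel--Tits theorem \cite[30.3]{Hu} it lies in a proper parabolic subalgebra, hence in a proper Levi subalgebra, which is excluded. So $V=0$, that is, $[\g,f_*]+\tilde\g_{\ge0}=\g$.

Consequently the image of $Gf_*$ in $\g/\tilde\g_{\ge0}$ contains an open neighbourhood of the class of $f_*$. This class lies in $\tilde\g_{\ge-2}/\tilde\g_{\ge0}$, and the orbit of $\tf$ under the centralizer of $\tilde h$ is dense in $\tilde\g_{-2}$. Hence $Gf_*$ meets $\tf+\tilde\g_{\ge-1}$. Apply $t^2\Ad(t^{\tilde h})$ and let $t\to0$.
\end{proof}

\begin{theorem}\label{obstruction}
Suppose that the generic $f$-oper has an $\tf$-flag over some field $\overline{K(\g,f)\gen y}$. Then $\tf\le f_*$ for every distinguished $f_*\ge f$.
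\end{theorem}

\begin{proof}
\emph{Step 1: specialization.} Choose $f_*$ in $S_f$. Let $F_0=\CC\gen u$ and $A_*=f_*+ue_*$. Over $F=F_0(\!(\eps)\!)$, with $\eps$ constant, $\eps^{-h_*}$ transforms $A_*$ into $\eps^{-2}(f_*+\eps^4ue_*)$. By Lemma \ref{slice}, $A_*$ is gauge equivalent to an $f$-oper $f+a$ over $F$.

Let $q\in\g^e$ be generic over $F$ and let $\tau$ be a new constant. The coordinates of $a+\tau q$ and the $y$ are differentially independent over $\CC$. So $f+a+\tau q$ has an $\tf$-flag over the algebraic closure of $F\gen{q,y}(\tau)$. By Lemma \ref{special} for the $\tau$-adic valuation, $f+a$ has one over $\overline{F\gen{q,y}}$, and hence so does $A_*$. Apply the lemma again, to $A_*$ and the Gauss extension of the $\eps$-adic valuation to $F\gen{q,y}$. Renaming $(q,y)$ as $y$, we find that $A_*$ has an $\tf$-flag over $\overline{F_0\gen y}$.

The Galois conjugates of this flag are also $\tf$-flags of $A_*$. Their sum is a point $c_0$ of the projective variety $Z=\operatorname{Sym}^d(G/\tilde P)$ over $F_0\gen y$, for some $d\ge1$.

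\emph{Step 2: an equivariant cycle.} The triple of $f_*$ defines a homomorphism $\rho:SL_2\to G$. It factors through $PGL_2$, since $f_*$ is even. Let $z$ be a differential indeterminate and put $E=\CC\gen{z,y}$, $t=z'$ and $\phi=t^{-1/2}\binom1z$. The matrix $\Phi=(\phi,\phi')$ has determinant $1$, and $\phi''=u\phi$ with $u=t^{1/2}(t^{-1/2})''$. This embeds $F_0\gen y$ in $E$, and $\rho(\Phi)\in G(E)$ transforms the zero connection into $A_*$.

For $\sigma=\left(\begin{smallmatrix}a_1&a_2\\a_3&a_4\end{smallmatrix}\right)\in SL_2(\CC)$, let $\sigma^*$ be the differential automorphism of $E$ that fixes $y$ and sends $z$ to $(a_3+a_4z)/(a_1+a_2z)$. It fixes $u$ and sends $\rho(\Phi)$ to $\rho(\sigma)\rho(\Phi)$. Therefore $c=\rho(\Phi)c_0\in Z(E)$ has the following property:
\begin{equation}\label{equivariant}
\text{$c$ is a sum of $\tf$-flags of the zero connection, and $\sigma^*c=\rho(\sigma)c$ for all $\sigma$.}
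\end{equation}
Replace $\partial$ by $\partial_z=t^{-1}\partial$, which does not affect \eqref{equivariant}. Then $E=\CC(z)\gen{w_1,\dots,w_r}$ with $w=(t,y)$, and
\begin{equation}\label{affine}
\sigma^*\partial_z=(a_1+a_2z)^2\partial_z\sigma^*,\qquad \sigma^*w_i\in\CC(z)^\times w_i+\CC(z).
\end{equation}

\emph{Step 3: descent.} Choose $\nu$ with $c\in Z(E_\nu)$, and suppose that $\nu_i>0$. By \eqref{affine} each $\sigma^*$ preserves $v_i$, so it acts on the residue field. If $\sigma^*w_i=bw_i+b_0$, it sends the residue $w$ of $\partial_zw_i/w_i$ to $(a_1+a_2z)^2(w+\partial_zb/b)$. Hence \eqref{affine} holds for the residue field. The reduction of $c$ is the sum of the reductions of its points, so it satisfies \eqref{equivariant} by Lemma \ref{special}. By \eqref{descent}, after finitely many steps we have \eqref{equivariant} with $c\in Z(\CC(z))$.

Now $c$ is an $SL_2$-equivariant morphism $\mathbb P^1\to Z$, and $c(z)=\exp(zf_*)c(0)$. Let $g\tilde P$ be a point of the cycle $c(0)$. The stabilizer of $0$ in $SL_2$ is connected, so it fixes this point. Thus $e_*,h_*\in\Ad(g)\tilde\g_{\ge0}$. Since $\exp(zf_*)g\tilde P$ is an $\tf$-flag of the zero connection, $f_*\in\Ad(g)\tilde\g_{\ge-2}$. Lemma \ref{finite} gives $\tf\le f_*$.
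\end{proof}

\begin{theorem}\label{classification}
\emph{(a)} Among the distinguished orbits whose closure contains $f$ there is a smallest one, $d(f)$, and
\[
K(\g,f)\cong K(\g,d(f))^{[N(f)]}.
\]
\emph{(b)} One has $K(\g_1,f_1)^{[m]}\cong K(\g_2,f_2)^{[n]}$ if and only if $\dim\g_1^{f_1}+2m=\dim\g_2^{f_2}+2n$ and some isomorphism $\g_1\to\g_2$ takes $d(f_1)$ to $d(f_2)$.
\end{theorem}
\begin{proof}
(a) Repeated use of Proposition \ref{reduction} leads to a distinguished $\tf\ge f$ with $K(\g,f)\cong K(\g,\tf)^{[N]}$ and gauge equivalent generic opers. By Theorem \ref{obstruction}, $\tf$ lies below every distinguished $f_*\ge f$.

(b) Sufficiency follows from (a). Conversely, isomorphic fields have the same differential transcendence degree, which gives the equality. Identify $\g_1$ with $\g_2$ by Proposition \ref{remember}. Theorem \ref{obstruction} gives $f_2\le d(f_1)$, hence $d(f_2)\le d(f_1)$. The opposite inequality follows by symmetry.
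\end{proof}

\begin{corollary}\label{inverse}
Let $f,\tf\in\g$ be nilpotents with $\dim\g^f-\dim\g^{\tf}=2N\ge0$. A homomorphism of Poisson vertex algebras $\W(\g,f)\to K(\g,\tf)^{[N]}$ exists if and only if $d(f)=d(\tf)$.
\end{corollary}
\begin{proof}
If $q$ is the image of the generators, then $H_f(q)=D_qHD_q^*$ with $D_q$ square, so $H^{-1}=\Omega(f+q)$. By Lemma \ref{recognition} the homomorphism extends to an isomorphism $K(\g,f)\cong K(\g,\tf)^{[N]}$. Now apply Theorem \ref{classification}(b). Automorphisms of $\g$ may be ignored, because the weighted Dynkin diagrams of distinguished orbits are invariant under diagram automorphisms \cite{CM}.
\end{proof}

\section{Maximizing the number of free fields}

So far we have compared W-algebras only with each other. To compare them with arbitrary Poisson fields, we show that oper forms of a generic distinguished oper cannot degenerate.

\begin{lemma}\label{complete}
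Let $f$ be distinguished, let $F$ have an admissible valuation, and let $A\in\g\otimes\OO$. Suppose that the residue field embeds, as a differential field, in some $\overline{K(\g,f)\gen y}$ so that $\bar A$ becomes gauge equivalent to the generic $f$-oper. If $g\in G(F)$ and $A^g$ is an $f$-oper, then $g\in G(\OO)$.
\end{lemma}
\begin{proof}
We may complete $F$ and pass to finite extensions. Write $A^g=f+\sum_{j\ge0}q_j$ with $q_j\in(\g^e\cap\g_j)\otimes F$.

We first show that $A^g$ is integral. If it is not, choose $\eps$ with $v(\eps)>0$ and $\min_j v(\eps^{j+2}q_j)=0$. Then $\eps^{-h}$ transforms $A^g$ into $\eps^{-2}B$, where
\[
B=f+\sum_j\eps^{j+2}q_j-\eps\eps'h,\qquad \bar B\in S_f\setminus\{f\}.
\]
The operator $T=\eps^2\partial+\ad B$ preserves $\g\otimes\OO$ and reduces to $\ad\bar B$. Since $A$ is integral, $\eps^{-2}T$ preserves some lattice $\Lambda$, and so $T^n\Lambda\subset\eps^{2n}\Lambda$ for all $n$. It follows that $\bar B$ is nilpotent. Hence it is conjugate to some $\tf>f$.

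Lifting the conjugating element to $G(\OO)$, we may assume that $\bar B=\tf$. By Lemma \ref{slice}, $A$ is gauge equivalent to an $\tf$-oper. By Lemma \ref{special}, $\bar A$ has an $\tf$-flag. Theorem \ref{obstruction} with $f_*=f$ gives $\tf\le f$, a contradiction.

Now take a Cartan decomposition $g=k_1\chi(\pi)k_2$, with $k_1,k_2\in G(\OO)$ and $\chi$ a cocharacter of $G$. Both $A^{k_1}$ and its transform by $\chi(\pi)$ are integral, and so is $\pi'/\pi$. Therefore the components of $A^{k_1}$ of positive $\chi$-weight vanish modulo $\pi$. If $\chi\ne0$, the reduction of $A^{k_1}$ lies in a proper parabolic subalgebra, and $\nabla_{\bar A}$ has a proper nonzero stable subspace. This contradicts Lemma \ref{constant}(b).
\end{proof}

We also note that the rank of a matrix over $\OO[\partial]$ is at least the rank of its reduction. Indeed, a relation among some of its rows can be multiplied on the left by a power of $\pi$ so as to be integral and nonzero modulo $\pi$.

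\begin{theorem}\label{minimal}
Let $L$ be any Poisson field such that $L^{[m]}\cong K(\g,f)^{[n]}$ for some $m,n\ge0$. Then $K(\g,d(f))$ embeds in $L$ as a Poisson vertex algebra. In particular the rank of $L$ is at least $\dim\g^{d(f)}$. If equality holds, then $L\cong K(\g,d(f))$.
\end{theorem}

\begin{proof}
By Theorem \ref{classification}(a) we may assume that $f$ is distinguished. Put $K=L^{[m]}=K(\g,f)^{[n]}$. We use coordinates $(u,y)$ on $K$, where $u=(u_1,\dots,u_r)$ are coordinates on $L$ and $y$ denotes the $2m$ free fields of $L^{[m]}$. Then $H^{-1}=H_L^{-1}\oplus J$ with $J$ constant and invertible, and $r-\dim\g^f=2(n-m)$.

\emph{Step 1: the connection descends to $L$.} By \eqref{schur}, $K\otimes_LM(H_L)=M(H)$ is the adjoint module of the generic $f$-oper. In particular $\deg H_L=\dim\g$. In a basis of $M(H_L)$, the structure constants of the Lie bracket satisfy a linear differential equation over $L$. By Lemma \ref{constant}(a) they lie in $L$. As $L$ is algebraically closed, $M(H_L)\cong\g\otimes L$ as a Lie algebra, and $\partial$ acts as $\nabla_A$ for some $A\in\g\otimes L$. After adjusting this identification by an automorphism of $\g$, the generic $f$-oper equals $A^g$ for some $g\in G(K)$.

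Put $\Sigma=H_L^{-1}-\Omega(A)$, an $r\times r$ matrix over $L(\partial)$. By \eqref{inverseH} and Lemma \ref{gauge},
\begin{equation}\label{rankbound}
(\Sigma\oplus J)+\Omega_g=d\Bigl(\sum_{i=1}^n\beta_i\,\delta\gamma_i\Bigr),
\end{equation}
where $\beta_i,\gamma_i$ are the free fields of $K(\g,f)^{[n]}$. The right side has rank at most $2n$. The identity also shows that $\Sigma$ has entries in $L[\partial]$.

\emph{Step 2: sending the free fields to infinity.} Let $t$ be a new constant. Choose a differential embedding $\iota:K\to\overline{K(t)}$ over $L$ with $\iota(y)=y/t$, and put $g_t=\iota(g)$. By the chain rule, $\iota$ takes the left side of \eqref{rankbound} to
\[
(\Sigma\oplus J)+(1\oplus t)\,\Omega_{g_t}\,(1\oplus t).
\]
So this matrix has rank at most $2n$.

Extend the $t$-adic valuation to a finite extension of $K(t)$ over which $g_t$ is defined. The residue field is $K$, and $A^{g_t}$ is an $f$-oper. By Lemma \ref{complete}, $g_t$ is integral. Let $g_0\in G(K)$ be its reduction. All partial derivatives with respect to the $u^{(j)}$ and $y^{(j)}$ are bounded. So by \eqref{omegag} the matrix $\Omega_{g_t}$ is integral and reduces to $\Omega_{g_0}$.

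The displayed matrix therefore reduces to $(\Sigma+\Omega^u_{g_0})\oplus J$. Here $\Omega^u$ is the upper left $r\times r$ block, that is, \eqref{omegag} computed with Fr\'echet derivatives in $u$ only. We conclude that $m\le n$ and
\begin{equation}\label{invariant}
\text{$A^{g_0}$ is an $f$-oper},\qquad \rk(\Sigma+\Omega^u_{g_0})\le2(n-m).
\end{equation}

\emph{Step 3: removing the dependence on $y$.} Put $E=L\gen y$. The entries of $g_0$ are algebraic over some $E_\nu$. If $\nu_i>0$, extend the degree valuation $v_i$ to the field which they generate over $E$. The algebraic closure of its residue field is isomorphic to $K$ over $L$. So $g_0$ is integral by Lemma \ref{complete}.

The partial derivatives with respect to the $u^{(j)}$ are bounded and induce the same partial derivatives on the residue field. Hence the reduction of $g_0$ again satisfies \eqref{invariant}. By \eqref{descent}, after finitely many steps we have \eqref{invariant} with $g_0\in G(L)$.

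\emph{Step 4: the embedding.} Write $A^{g_0}=f+q$. By \eqref{invariant}, $\Sigma+\Omega^u_{g_0}=PQ$, where $P$ and $Q$ are matrices over $L(\partial)$ of sizes $r\times2(n-m)$ and $2(n-m)\times r$. By Lemma \ref{gauge} and \eqref{schur},
\[
H_L^{-1}=\Omega(f+q)+PQ=\begin{pmatrix}D_q^*&P\end{pmatrix}\begin{pmatrix}H_f(q)^{-1}&0\\0&1\end{pmatrix}\begin{pmatrix}D_q\\Q\end{pmatrix}.
\]
All three factors are square, so all are invertible. Inverting gives $D_qH_LD_q^*=H_f(q)$. The rows of $D_q$ are independent, so the coordinates of $q$ are differentially independent. Thus $q$ embeds $\W(\g,f)$, and hence $K(\g,f)$, in $L$. If $r=\dim\g^f$, then $PQ=0$ and Lemma \ref{recognition} gives $L\cong K(\g,f)$.
\end{proof}

\begin{corollary}\label{maximal}
The largest $m$ such that $K(\g,f)\cong L^{[m]}$ for some Poisson field $L$ is $N(f)$. For this $m$ one necessarily has $L\cong K(\g,d(f))$. In particular, no $\beta\gamma$-system can be split off from $K(\g,f)$ if and only if $f$ is distinguished.
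\end{corollary}
\begin{proof}
Theorem \ref{classification}(a) shows that $m=N(f)$ is attained. The rank of $L$ is $\dim\g^f-2m$, so the rest is Theorem \ref{minimal}.
\end{proof}

\section{Examples and a table}

For classical $\g$ the orbit $d(f)$ can be read from the partition of $f$, by the description of distinguished orbits and of the closure order in \cite{CM}. In type A it is the principal orbit. In type C it is the least partition into distinct even parts that dominates the partition of $f$. In types B and D the same holds with distinct odd parts.

\begin{examples}
Let $\g=\mathfrak{sl}_2$, with the zero nilpotent and the generic connection $\left(\begin{smallmatrix}a&b\\z&-a\end{smallmatrix}\right)$. The isomorphism of Proposition \ref{reduction} is given by
\[
\gamma=z,\qquad\beta=-\frac az+\frac{z'}{4z^2},\qquad q=bz+p^2+p',\quad\text{where } p=a-\frac{z'}{2z}.
\]
This is the classical form of the construction of \cite{Se,Ad}.

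For the minimal orbit of G$_2$, the weights in Step 1 of that proposition are $0,0,1,1,2,2,2,3$. Two $\beta\gamma$-systems split off, and the weights $2,2,2,3$ of the orbit G$_2(a_1)$ remain.

For the orbit $5,3,2,2$ of D$_6$, which is worked out in \cite{EJK}, the orbit $d(f)$ is $7,5$ and $N(f)=4$.

The orbits B$_3$ and C$_3$ of F$_4$ are incomparable, the first being even and the second odd. Both have $d(f)=\mathrm F_4(a_2)$ and $N(f)=1$. So their Poisson fields are isomorphic.
\end{examples}

The $157$ nilpotent orbits of the exceptional algebras give $26$ minimal models. The table lists them, with the rank $\dim\g^{d(f)}$ in brackets. The first entry in each row is $d(0)$, and $N(0)$ is the largest number of $\beta\gamma$-systems that split off from the affine algebra.

\begin{center}
\def\arraystretch{1.4}
\begin{tabular}{l|l|c}
\multicolumn{3}{c}{\bf Minimal models in exceptional types}\\
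\hline
Type&Distinguished orbits&$N(0)$\\
\hline
G$_2$&G$_2(a_1)$ [4], G$_2$ [2]&5\\
F$_4$&F$_4(a_3)$ [12], F$_4(a_2)$ [8], F$_4(a_1)$ [6], F$_4$ [4]&20\\
E$_6$&E$_6(a_3)$ [12], E$_6(a_1)$ [8], E$_6$ [6]&33\\
E$_7$&E$_7(a_5)$ [21], E$_7(a_4)$ [17], E$_7(a_3)$ [13], E$_7(a_2)$ [11], E$_7(a_1)$ [9], E$_7$ [7]&56\\
E$_8$&E$_8(a_7)$ [40], E$_8(b_6)$ [28], E$_8(a_6)$ [24], E$_8(b_5)$ [22], E$_8(a_5)$ [20], E$_8(b_4)$ [18],&104\\
&E$_8(a_4)$ [16], E$_8(a_3)$ [14], E$_8(a_2)$ [12], E$_8(a_1)$ [10], E$_8$ [8]&
\end{tabular}
\end{center}

\end{document}
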